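\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\OO}{\mathcal O}
\newcommand{\p}{\mathfrak p}
\newcommand{\Kb}{\overline{K}}
\newcommand{\App}{\operatorname{App}}
\newcommand{\Sw}{\operatorname{Sw}}
\newcommand{\la}{\lambda}
\newcommand{\st}[1]{\vskip 1mm\noindent{\bf #1}\ }
\newcommand{\stst}[1]{\vskip 1mm\noindent\hskip6mm{\bf #1}\ }

\begin{document}
\title[Approximate roots and factorization modulo prime powers]{Approximate roots in the factorization of polynomials modulo powers of a large prime}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{polynomial factorization, prime power, Galois ring, approximate root, key polynomial, residual polynomial}
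\subjclass[2020]{Primary 11Y16; Secondary 11S05, 11T06, 68W30}

\begin{abstract}
We give a randomized algorithm that factors a monic polynomial of degree $n$ into irreducible polynomials modulo $p^k$, in time polynomial in $n$, $k$ and $\log p$, for every prime $p\ge 16^{\min(n,k)}$. The exponent $k$ is part of the input, and nothing is assumed about the discriminant. Polynomial-time algorithms were known for $k\le4$, and for $k$ large with respect to the discriminant. We also show that absolute irreducibility modulo $p^k$ can be decided in deterministic polynomial time whenever $p\nmid n$ or $p\ge k$.
\end{abstract}

\maketitle

\section{Introduction}

Polynomials can be factored in randomized polynomial time over the field $\F_p$ and over the ring $\Z_p$. The rings $\Z/p^k\Z$ that lie in between are much less understood. Factorization over them is not unique, and a polynomial that is irreducible over $\Z_p$ may have exponentially many factors modulo $p^k$. The basic problem, as formulated by A. Dwivedi, R. Mittal and N. Saxena \cite[\S1]{DMS}, is to find a nontrivial factor of a polynomial $f(x)$ of degree $n$ modulo $p^k$, or to decide that there is none, in randomized time polynomial in $n$ and $k\log p$.

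The known solutions cover the two ends of the range of $k$. Let $\delta$ be the $p$-adic valuation of the discriminant of $f(x)$. For $k>\delta$, J. von zur Gathen and S. Hartlieb reduced the problem to factorization over $\Z_p$ \cite{GH}; for the irreducibility test, $k>2\delta/n$ is enough, by a result of J.-D. Bauch, E. Nart and H. Stainsby \cite{BNS}. At the other end, the case $k=2$ is due to A. S\u al\u agean \cite{Sal}, the case $k=3$ was raised by C. Sircana \cite{Sir}, and all $k\le4$ were settled in \cite{DMS}. Beyond this, one can find linear factors for every $k$ \cite{BLQ}, and factors of bounded degree for bounded $k$ \cite{CDS}. To our knowledge, the literature contains no polynomial-time irreducibility test for $k\ge5$, however large $p$ may be.

In this paper we solve the problem for all exponents $k$ at once, provided that $p\ge16^{\min(n,k)}$. For these primes we compute a complete factorization modulo $p^k$ in randomized time polynomial in $n$, $k$ and $\log p$ (Theorem \ref{main}). The size of $p$ is used only in a question about finite fields, which disappears when the residue field may be extended. Accordingly, irreducibility over all Galois rings of characteristic $p^k$ can be decided in deterministic polynomial time under the much weaker assumption that $p\nmid n$ or $p\ge k$ (Theorem \ref{absolute}).

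The method is to search for a lift of $f(x)$ that is reducible over $\Z_p$. Such a lift splits with respect to some key polynomial $\phi(x)$, in the sense of S. MacLane \cite{Mac}, and this polynomial depends a priori on the unknown lift. It is known, from the work of S. Abhyankar and T. Moh \cite{AM} and of A. Poteaux and M. Weimann \cite{PW}, that approximate roots are key polynomials when $p$ does not divide their exponent. Modulo $p^k$, all lifts have the same approximate roots. Our main observation is that, unless $\phi(x)$ already divides $f(x)$ modulo $p^k$, a change of lift affects only the \emph{constant term} of the relevant residual polynomial. This complements \cite{BNS}, where the precision is high enough for the residual polynomials not to change at all.

The paper is organized as follows. Section 2 collects the facts on key polynomials and residual polynomials that we need. In section 3 we prove that reducible lifts, if they exist, can be found in one of a few explicit cosets of lattices (Theorem \ref{structure}). In section 4 we show that they form a substantial part of this coset when $p$ is large. Section 5 contains the two algorithms and an example, and section 6 discusses the remaining primes.

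We do not solve the problem for all primes. If $p$ is below our bound, but $p\nmid n$ or $p\ge k$, the algorithm is still correct, at the cost of a factor $2^{O(\min(n,k)^2)}$ in the running time. The primes $p<k$ that divide $n$ are not treated.

\section{Key polynomials and reducibility over a $p$-adic field}
We fix a prime $p$ and a finite unramified extension $K$ of $\Q_p$, with ring of integers $\OO$. Except in section \ref{secabs}, the algorithms need only $K=\Q_p$. We denote by $v$ the valuation of an algebraic closure $\Kb$, normalized by $v(p)=1$, and we put $G=\operatorname{Gal}(\Kb/K)$. A bar indicates reduction to $\overline{\F}_p$. The \emph{degree} of $z\in\Kb$ is $[K(z)\colon K]$. A monic polynomial over a finite field is called \emph{primary} if it is a power of an irreducible polynomial.

A monic polynomial $f\in\OO[x]$ is \emph{reducible modulo $p^k$} if it is congruent to a product of two monic polynomials of positive degree. This is the usual notion, because a polynomial over $\OO/p^k\OO$ that is nonzero modulo $p$ is a unit times a monic polynomial \cite[Ch.~XIII]{McD}. A \emph{lift} of $f$ is a monic $F\in\OO[x]$ with $F\equiv f\pmod{p^k}$. Thus, $f$ is reducible modulo $p^k$ if and only if some lift is reducible in $\OO[x]$.

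\subsection{Discs and their key polynomials}
The material of this subsection and the next one is classical; see \cite{Mac}, \cite{APZ} and \cite{HN}. We include the short proofs in the form that we shall use.

\begin{definition}
A \emph{disc} is a set $D=\{z\in\Kb\mid v(z-\theta)\ge\rho\}$, where $\theta\in\Kb$ is integral and $\rho\ge0$ is rational. Two elements $z,z'\in D$ are \emph{adjacent} if $v(z-z')>\rho$. A \emph{centre} of $D$ is an element of $D$ of least degree, and a \emph{key polynomial} of $D$ is the minimal polynomial over $K$ of a centre.
\end{definition}

We fix a disc $D$, a centre $\theta$ and its key polynomial $\phi\in\OO[x]$, and we write $D^G=\bigcup_{\sigma\in G}\sigma D$. Choose $\pi\in\Kb$ with $v(\pi)=\rho$. For $g\in\Kb[x]$, let $\mu(g)$ be the least valuation of a coefficient of $g(\theta+\pi Z)$. Then $\mu$ is a valuation that depends only on $D$. It is nonnegative on $\OO[x]$, and
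$$
\mu(x-\beta)=\min\{\rho,v(\theta-\beta)\},\qquad v(g(z))\ge\mu(g)\quad(z\in D).
$$
If $g\ne0$, we divide $g(\theta+\pi Z)$ by a constant of valuation $\mu(g)$ and we reduce. We get a nonzero polynomial $\tilde g\in\overline{\F}_p[Z]$, defined up to a constant factor. By writing $g$ as a product of linear factors, we see that for $z\in D$,
\begin{equation}\label{adjacent}
z\mbox{ is adjacent to a root of }g\iff\tilde g\bigl(\,\overline{(z-\theta)/\pi}\,\bigr)=0.
\end{equation}
The following data are attached to $D$:
\begin{itemize}
\item $m=\deg\phi$ and $\la=\mu(\phi)$;
\item $L=K(\theta)$, with ramification index $e_L$ and residue field $\F$;
\item $e$, the least positive integer such that $e\la\in v(L^*)$.
\end{itemize}
The next lemma shows that $m$, $\la$, $e_L$, $\F$ and $e$ do not depend on the centre.

\begin{lemma}\label{basic}{\quad}
\begin{itemize}
\item[a)] If $a\in K[x]$ is nonzero and $\deg a<m$, then $\mu(a-a(\theta))>\mu(a)=v(a(\theta))$. Hence, for $z\in D$, the value group and the residue field of $K(z)$ contain those of $L$, and $m$ divides the degree of $z$. Also, every $\sigma\in G$ with $\sigma D=D$ acts trivially on $\F$.
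\item[b)] If $a_i\in K[x]$ and $\deg a_i<m$, then $\mu\bigl(\sum_ia_i\phi^i\bigr)=\min_i\{v(a_i(\theta))+i\la\}$.
\item[c)] If $g\in K[x]$ is monic, then $\mu(g)\le\la\deg g/m$, with equality if and only if all roots of $g$ lie in $D^G$. A monic $g\in K[x]$ of degree $m$ is a key polynomial of $D$ if and only if $\mu(g)\ge\la$.
\item[d)] If $a\in\OO[x]$, $\deg a<m$ and $a\not\equiv0\pmod{p^k}$, then $\mu(a)\le k-1+\la$.
\end{itemize}
\end{lemma}

\begin{proof}
a) The roots of $a$ have degree less than $m$, so they lie outside $D$ and $\tilde a$ is constant. This is the first assertion. It implies that $a(z)/a(\theta)$ has residue $1$ for all $z\in D$. Since every element of $L^*$ has the form $a(\theta)$, we get the inclusions, and therefore $m\mid[K(z)\colon K]$. For the last assertion, take $z=\sigma\theta$.

b) The reductions $\tilde a_i$ are constant, and the powers of the nonconstant polynomial $\tilde\phi$ are linearly independent.

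c) Let $\theta_1,\dots,\theta_m$ be the roots of $\phi$, and put $h(\beta)=\sum_i\min\{\rho,v(\beta-\theta_i)\}$. By Galois symmetry, $h(\theta_j)=\la$ for all $j$, and $m\mu(g)=\sum_\beta h(\beta)$, where $\beta$ runs over the roots of $g$ with multiplicities. Given $\beta$, let $\theta_j$ be a root nearest to it. Then $v(\theta_j-\theta_i)\ge v(\beta-\theta_i)$ for all $i$, so that $h(\beta)\le h(\theta_j)$ term by term. If $v(\beta-\theta_j)\ge\rho$, all terms are equal; otherwise, the inequality for $i=j$ is strict. This proves the first assertion. The second follows, because a monic polynomial of degree $m$ with a root in $D$ is a key polynomial.

d) Write $a=p^ja'$, with $j\le k-1$ and $a'$ primitive. Let $g\in K[x]$ be the monic factor of $a'$ that collects its integral roots. We have $\mu(x-\beta)=v(\beta)$ for nonintegral $\beta$, so Gauss's lemma gives $\mu(a')=\mu(g)$. By c), $\mu(g)\le\la$.
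\end{proof}

\subsection{Residual polynomials}
Choose $b\in K[x]$ with $\deg b<m$ and $v(b(\theta))=e\la$. For $z\in D$, define
$$
Y(z)=\overline{\phi(z)^e/b(z)}=\overline{\phi(z)^e/b(\theta)}.
$$
This element belongs to the residue field of $K(z)$. It is the value at $\overline{(z-\theta)/\pi}$ of a nonconstant polynomial $\tilde Y(Z)$, the reduction of $\phi(\theta+\pi Z)^e/b(\theta)$.

\begin{definition}\label{defR}
Let $g\in K[x]$ be monic, with $\deg g=rm$ and $\mu(g)=r\la$, and suppose that $r=de$ for a positive integer $d$. Write $g=\sum_{i\le r}a_i\phi^i$, with $\deg a_i<m$. The \emph{residual polynomial} of $g$ is the monic polynomial
$$
R(g)(y)=\sum_{j=0}^d\overline{a_{je}(\theta)/b(\theta)^{d-j}}\;y^j\in\F[y].
$$
\end{definition}

If $e\nmid i$, then $(r-i)\la\notin v(L^*)$, so that $\mu(a_i\phi^i)>r\la$. Hence, by a) and b) of Lemma \ref{basic},
\begin{equation}\label{reduction}
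\tilde g(Z)=R(g)(\tilde Y(Z)),\quad\mbox{up to a constant factor}.
\end{equation}

\begin{lemma}\label{residual}
Let $g$ be as in Definition \ref{defR}.
\begin{itemize}
\item[a)] The roots of $R(g)$ are the elements $Y(\alpha)$, for $\alpha\in D$ a root of $g$.
\item[b)] If $R(g)$ is not primary, then $g$ is reducible.
\item[c)] If $R(g)$ is irreducible and different from $y$, then $g$ is irreducible.
\end{itemize}
\end{lemma}

\begin{proof}
Item a) follows from (\ref{adjacent}) and (\ref{reduction}), because $\tilde Y$ is surjective on $\overline{\F}_p$.

Suppose that $g$ is irreducible, and let $\alpha$, $\sigma\alpha$ be two of its roots in $D$. Then $\sigma D=D$, so that $\sigma$ fixes $\F$, and $Y(\sigma\alpha)=\sigma Y(\alpha)$. Thus, all roots of $R(g)$ are conjugate over $\F$. This proves b).

In c), take a root $\alpha\in D$ of $g$. Since $Y(\alpha)\ne0$, we have $v(\phi(\alpha))=\la$. The ramification index of $K(\alpha)$ is then at least $e\,e_L$, and its residue field contains $\F(Y(\alpha))$, which has degree $d$ over $\F$. Hence, the degree of $\alpha$ is at least $edm=\deg g$.
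\end{proof}

\subsection{The disc on which a polynomial splits}
\begin{definition}
We say that $F\in K[x]$ \emph{splits on $D$} if it has two roots $\alpha,\alpha'\in D$ such that no irreducible polynomial of $K[x]$ has both a root adjacent to $\alpha$ and a root adjacent to $\alpha'$.
\end{definition}

\begin{lemma}\label{split}
Let $F\in\OO[x]$ be monic of degree $n$, with two roots that are not conjugate over $K$. There is a disc $D$ such that $F$ splits on $D$ and all roots of $F$ lie in $D^G$. For this disc:
\begin{itemize}
\item[a)] $n=rm$, with $r\ge2$, and $\mu(F)=r\la$.
\item[b)] Every $F'\in K[x]$ with $\mu(F'-F)>\mu(F)$ is reducible.
\item[c)] If $v(F(\theta))=r\la$, then $R(F)$ is defined and it is not primary.
\end{itemize}
\end{lemma}

\begin{proof}
Fix a root $\alpha'$ of $F$ and put
$$
\rho=\min_{F(\alpha)=0}\ \max_{\sigma\in G}\ v(\sigma\alpha-\alpha').
$$
This is a nonnegative rational number. Let $D=\{z\mid v(z-\alpha')\ge\rho\}$. All roots of $F$ lie in $D^G$. Take a root $\alpha\in D$ at which the minimum is attained. If $\beta$ were adjacent to $\alpha$ and $\sigma\beta$ adjacent to $\alpha'$, we would have $v(\sigma\alpha-\alpha')>\rho$, which is false. Thus, $F$ splits on $D$.

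Item a) follows from a) and c) of Lemma \ref{basic}, since $F$ has at least two irreducible factors. In b), the polynomials $F$ and $F'$ have the same reduction; by (\ref{adjacent}), $F'$ has roots adjacent to $\alpha$ and to $\alpha'$.

In c), we have $r\la\in v(L^*)$, so that $e\mid r$ and $R(F)$ is defined. Its constant term is nonzero. Suppose that $R(F)$ is a power of an irreducible polynomial $\psi_0\ne y$. Every element of $L$ has the form $a(\theta)$ with $\deg a<m$, so we can lift the coefficients of $\psi_0$ and construct $g\in K[x]$ with $R(g)=\psi_0$. This $g$ is irreducible by Lemma \ref{residual}. By (\ref{adjacent}) and (\ref{reduction}), it has roots adjacent to $\alpha$ and to $\alpha'$, a contradiction.
\end{proof}

\section{Approximate roots and reducible lifts}
Let $F\in\OO[x]$ be monic of degree $n$, and let $r$ be a divisor of $n$ with $p\nmid r$. The \emph{approximate root} $\App_r(F)$ is the unique monic polynomial $\Phi$ of degree $m=n/r$ such that $\deg(F-\Phi^r)<n-m$. Its coefficients are found one after another by comparing the coefficients of $x^{n-1},\dots,x^{n-m}$, and they are polynomials over $\Z[1/r]$ in those of $F$. Thus, $\App_r(F)\in\OO[x]$, and its class modulo $p^k$ depends only on $F$ modulo $p^k$.

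In this section we fix $k\ge1$ and a monic $f\in\OO[x]$ of degree $n$, and we put $M=\min(n,k)$. We assume that $f\equiv\phi_0^\ell\pmod p$, where $\ell\ge2$ and $\phi_0\in\OO[x]$ is monic and irreducible modulo $p$. In all other cases, reducibility modulo $p^k$ is decided by Hensel's lemma.

Let $\phi\in\OO[x]$ be monic and irreducible of degree $m<n$, and let $\theta$ be a root of $\phi$. For $\gamma\in\Q$ we define
\begin{equation}\label{defU}
U_\gamma(\phi)=\{u\in\OO[x]\mid\deg u<m,\ \ v\bigl(f(\theta)+p^ku(\theta)\bigr)\ge\gamma\}.
\end{equation}
This set is empty or a coset of an $\OO$-lattice, and it does not depend on the choice of $\theta$. Each of its elements gives a lift $F_u=f+p^ku$.

\begin{theorem}\label{structure}
Suppose that $p\nmid n$ or $p\ge k$. Suppose that $f$ is reducible modulo $p^k$, but it is irreducible in $\OO[x]$ and it is not divisible by $\phi_0$ modulo $p^k$. Then $n$ has a divisor $r$, with $2\le r\le M$ and $p\nmid r$, that has the following property.

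Let $\phi\in\OO[x]$ be monic, with $\phi\equiv\App_r(f)\pmod{p^k}$, and suppose that $\phi$ does not divide $f$ modulo $p^k$. Then $\phi$ is a key polynomial of a disc, and there exists $\gamma\in v(L^*)$, with $k\le\gamma<2k$, such that $U=U_\gamma(\phi)$ is nonempty and one of the following holds:
\begin{itemize}
\item[a)] $F_u$ is reducible for all $u\in U$.
\item[b)] There is a monic $\psi\in\F[y]$, of degree $d\ge2$ dividing $r$, such that $\gamma=de\la$ and
$$
R(F_u)=\psi(y)+c(u),\qquad c(u)=\overline{F_u(\theta)/b(\theta)^d},
$$
for all $u\in U$. For at least one $u\in U$, this polynomial is not primary. Moreover, $c(U)$ is an affine subspace of $\F$ over a subfield $\kappa$ with $d\,[\F\colon\kappa]\le M$.
\end{itemize}
\end{theorem}

Therefore, the lifts that have to be examined are described by linear conditions, and the only nonlinear question that remains concerns the translates $\psi+c$ of a single polynomial over a finite field.

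The proof needs the following property of approximate roots, which is essentially contained in \cite{AM} and \cite{PW}.

\begin{lemma}\label{app}
Let $D$ be a disc, and let $F\in\OO[x]$ be monic, with $\deg F=rm$, $\mu(F)=r\la$ and $p\nmid r$. Then $\App_r(F)$ is a key polynomial of $D$.
\end{lemma}

\begin{proof}
Take any key polynomial $\phi$, and let $a$ be the coefficient of $\phi^{r-1}$ in the $\phi$-adic expansion of $F$. If $a=0$, then $\phi=\App_r(F)$. Otherwise, $\deg(F-\phi^r)=(r-1)m+\deg a$. By b) of Lemma \ref{basic}, $\mu(a)\ge\la$, so that $\phi'=\phi+a/r$ is a key polynomial, by c) of the same lemma. The binomial formula gives $\deg(F-\phi'^{\,r})<(r-1)m+\deg a$. Thus, the process stops after finitely many steps.
\end{proof}

\begin{proof}[Proof of Theorem \ref{structure}]
Let $gh$ be a reducible lift of $f$, with $g,h$ monic. After adding a suitable integer multiple of $p^k$ to $g$, we may assume that $g$ and $h$ are coprime in $K[x]$. We apply Lemma \ref{split} to $F=gh$, and we obtain a disc $D$ and an integer $r\ge2$. If $\mu(F)<k$, then $\mu(f-F)>\mu(F)$, and $f$ would be reducible in $\OO[x]$. Hence,
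\begin{equation}\label{lower}
r\la\ge k.
\end{equation}

We first bound $r$. The residues of the roots of $F$ are conjugate over $\OO/p\OO$, so that $\rho>0$ by its definition. Thus, all elements of $D$ have the same residue, which is a root of $\overline{\phi_0}$, and $\mu(\phi_0)>0$. Let $\kappa\subset\F$ be the field generated over $\OO/p\OO$ by this residue. If $m_0=\deg\phi_0$, we have
$$
m=m_0\,e_L\,[\F\colon\kappa],\qquad\ell=r\,e_L\,[\F\colon\kappa].
$$
Let $\eta$ be a root of $\phi_0$. The ring $\OO[\eta]$ is an unramified discrete valuation ring, and $\phi_0$ does not divide $F$ modulo $p^k$; hence, $v(F(\eta))\le k-1$. Since all roots $\alpha$ of $F$ lie in $D^G$, the two expressions for the resultant of $F$ and $\phi_0$ give
$$
m_0(k-1)\ge m_0\,v(F(\eta))=\sum\nolimits_\alpha v(\phi_0(\alpha))\ge n\,\mu(\phi_0),
$$
that is, $\ell\,\mu(\phi_0)\le k-1$. We claim that $\mu(\phi_0)\ge1/e_L$. If $m_0<m$, then $\mu(\phi_0)$ is a positive element of $v(L^*)$, by Lemma \ref{basic}. If $m_0=m$, then $e_L=1$, $r=\ell$, and every key polynomial is congruent to $\phi_0$ modulo $p$, so that $\mu(\phi_0)\ge\min\{\la,1\}$. Here $\la<1$ would imply $r\la\le k-1$, against (\ref{lower}). This proves the claim, and we deduce
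\begin{equation}\label{boundr}
r\,[\F\colon\kappa]\le\min\{\ell,k-1\}\le M.
\end{equation}
In particular $p\nmid r$, because $r\mid n$ and $r<k$.

By Lemma \ref{app}, $\Phi=\App_r(F)$ is a key polynomial of $D$. Let $\phi$ be as in the statement, so that $\phi\equiv\Phi\pmod{p^k}$. The remainder $a$ of $F$ modulo $\Phi$ is nonzero modulo $p^k$. By b) and d) of Lemma \ref{basic},
$$
r\la=\mu(F)\le\mu(a)\le k-1+\la.
$$
Since $r\ge2$, we get $\la\le k-1$. Therefore, $\mu(\phi-\Phi)>\la$, and $\phi$ is a key polynomial of $D$ too. Let $\theta\in D$ be a root of $\phi$, and put $\gamma=v(F(\theta))$. This is the $\mu$-value of the remainder of $F$ modulo $\phi$, and the same argument gives
\begin{equation}\label{key}
k\le r\la\le\gamma<k+\la<2k.
\end{equation}

Now write $F=f+p^k(u_0+\phi w)$, with $u_0,w\in\OO[x]$ and $\deg u_0<m$. Clearly, $u_0\in U$. For any $u\in U$ we have
\begin{equation}\label{difference}
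F_u-F=p^k(u-u_0)-p^k\phi w.
\end{equation}
The first term has degree less than $m$, and it takes the value $F_u(\theta)-F(\theta)$ at $\theta$; hence, its $\mu$-value is at least $\gamma$. The second term has $\mu$-value at least $k+\la$, which is greater than $\gamma$ by (\ref{key}).

If $\gamma>r\la$, then $\mu(F_u-F)>\mu(F)$, and we get a) by Lemma \ref{split}.

Suppose that $\gamma=r\la$. By Lemma \ref{split}, $R(F)$ is defined and it is not primary; in particular, its degree $d=r/e$ is at least $2$. We have $\mu(F_u)\ge r\la$, and equality holds by c) of Lemma \ref{basic}, so that $R(F_u)$ is defined. By b) of that lemma, the second term of (\ref{difference}) does not contribute to $R(F_u)$. The first term changes only the $0$-th coefficient of the $\phi$-adic expansion. Thus, $R(F_u)=\psi+c(u)$, where $\psi=R(F)-R(F)(0)$, and $R(F_{u_0})=R(F)$ is not primary.

Finally, $c(U)-c(u_0)$ is the set of residues of $z/b(\theta)^d$, where $z$ runs over the ideal $\{z\in p^k\OO[\theta]\mid v(z)\ge\gamma\}$ of $\OO[\theta]$. Since $\OO[\theta]$ maps onto $\kappa$, this set is a $\kappa$-subspace. The bound for $d\,[\F\colon\kappa]$ follows from (\ref{boundr}).
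\end{proof}

\section{Translates of a polynomial over a finite field}
In case b) of Theorem \ref{structure} we know that one translate of $\psi$ is not primary. In this section we show that many translates have this property. We cannot expect a fixed limit distribution: it may well happen that all translates in a subspace are irreducible. What we need is a gap between this case and all the others.

\begin{theorem}\label{gap}
Let $\kappa\subset\F$ be finite fields of characteristic $p$, with $|\kappa|=q$, and let $\psi\in\F[y]$ be monic of degree $d\ge2$, with $p\nmid d$. Put $N=d\,[\F\colon\kappa]$, and suppose that $q\ge16^N$. Let $A$ be an affine $\kappa$-subspace of $\F$. If $\psi+c$ is not primary for some $c\in A$, then it is not primary for at least $|A|/(2N)$ elements $c\in A$.
\end{theorem}

The proof combines the usual cohomological argument for Chebotarev's theorem with a variant of Burnside's lemma.

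\begin{lemma}\label{burnside}
Let $\Gamma$ be a group of permutations of a set $\Omega$ of $N$ elements, and let $C\subset\Gamma$ be a coset of a normal subgroup $\Gamma_0$. If some element of $C$ is not an $N$-cycle, then at least $|C|/N$ elements of $C$ are not $N$-cycles.
\end{lemma}

\begin{proof}
Suppose that $g\in C$ has a cycle of length $j<N$. For $h\in\Gamma$, consider the permutation of $\Omega^j$ given by
$$
T_h(\omega_1,\dots,\omega_j)=(h\omega_j,h\omega_1,\dots,h\omega_{j-1}).
$$
Its fixed points are in bijection with those of $h^j$ on $\Omega$; in particular, there are at most $N$ of them. Let $\omega$ be a fixed point of $T_g$, and let $\Gamma_0$ act diagonally on $\Omega^j$. For $\tau\in\Gamma_0$, the point $\tau\omega$ is fixed by $T_h$ for $h=\tau g\tau^{-1}\in C$. It is then fixed by $T_{\tau'h}$ for every $\tau'\in\Gamma_0$ that stabilizes $\tau\omega$. Summing over the orbit of $\omega$, we find at least $|\Gamma_0|=|C|$ pairs $(h,\omega')\in C\times\Omega^j$ with $T_h\omega'=\omega'$. Hence, $h^j$ has a fixed point for at least $|C|/N$ elements $h\in C$, and none of these is an $N$-cycle.
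\end{proof}

\begin{proof}[Proof of Theorem \ref{gap}]
Fix $c_0\in A$ such that $\psi+c_0$ is not primary. The $\kappa$-lines of $A$ through $c_0$ partition $A\setminus\{c_0\}$. Thus, it suffices to show that, for every $c_1\in\F^*$, the polynomial $\psi+c_0+tc_1$ is not primary for at least $q/(2N)+1$ values $t\in\kappa$.

Consider the finite morphism of degree $N$,
$$
\operatorname{Spec}\F[y]\longrightarrow\A^1=\operatorname{Spec}\kappa[t],\qquad t=-(\psi(y)+c_0)/c_1.
$$
Its fibre over $t\in\kappa$ is the spectrum of $\F[y]/(\psi+c_0+tc_1)$. Over $\overline\kappa$, it is the disjoint union of $s=[\F\colon\kappa]$ polynomial maps of degree $d$. Since $p\nmid d$, it is generically \'etale, it is tame at infinity, and its discriminant over $\A^1$ has degree $s(d-1)\le N-1$. Let $B$ be the set of geometric branch points in $\A^1$, and let $W$ be the complement of the branch locus. Let $\Gamma\subset S_N$ be the arithmetic monodromy group, $\Gamma_0$ the geometric one, and $C$ the coset of $\Gamma_0$ that induces the $q$-th power map on constants. For $t\in W(\kappa)$, the polynomial $\psi+c_0+tc_1$ is separable, so it is primary if and only if the Frobenius element $\operatorname{Fr}_t\in C$ is an $N$-cycle.

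The orbits of a decomposition group at $t=0$ correspond to the distinct irreducible factors of $\psi+c_0$, so this group is intransitive. It meets $C$, because the point $t=0$ is rational. By Lemma \ref{burnside}, the proportion $\epsilon$ of $N$-cycles in $C$ satisfies $\epsilon\le1-1/N$.

Let $P=1\oplus S$ be the permutation representation of $S_N$, and let $\chi_i$ be the character of $\bigwedge^iS$, of degree $n_i=\binom{N-1}i$. The function $\det(1-h\mid S)$ takes the value $N$ on $N$-cycles and $0$ elsewhere. Hence, the characteristic function of the $N$-cycles is
\begin{equation}\label{hooks}
\frac1N\sum_{i=0}^{N-1}(-1)^i\chi_i.
\end{equation}
Let $\mathcal F_i$ be the lisse sheaf on $W$ attached to $\bigwedge^iS$. It has finite monodromy, so it is pure of weight zero. We use three standard results, recalled in \cite[Ch.~2]{Katz}: the trace formula, the bound $\sqrt q$ for the eigenvalues of Frobenius on $H^1_c$ \cite{Del}, and the Euler--Poincar\'e formula. The first two give
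$$
\Bigl|\sum_{t\in W(\kappa)}\chi_i(\operatorname{Fr}_t)-\frac q{|C|}\sum_{h\in C}\chi_i(h)\Bigr|\le\sqrt q\,\dim H^1_c(W_{\overline\kappa},\mathcal F_i),
$$
where the main term is the trace on $H^2_c$. Since $\mathcal F_i$ is tame at infinity, the third gives
$$
\dim H^1_c=\dim H^2_c+n_i(|B|-1)+\sum_{x\in B}\Sw_x(\mathcal F_i)\le n_i\sum_{x\in B}(1+b_x),
$$
where $b_x$ is the largest break of $P$ at $x$. As $P$ is ramified at $x$, its Artin conductor at $x$ is at least $1+b_x$. The sum of these conductors is the degree of the discriminant \cite[VI, \S3]{Ser}. Therefore, $\dim H^1_c\le n_i(N-1)$.

By (\ref{hooks}), there are at most $\epsilon q+2^{N-1}\sqrt q$ values $t\in W(\kappa)$ for which $\operatorname{Fr}_t$ is an $N$-cycle. Since $|B|\le N-1$, the number of values that we want to count is at least
$$
\frac qN-(N-1)-2^{N-1}\sqrt q.
$$
Now $N\ge2$, so that $\sqrt q\ge4^N\ge2^{N+1}N$. This implies that both $2^{N-1}\sqrt q$ and $N$ are at most $q/(4N)$, and the number above is at least $q/(2N)+1$.
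\end{proof}

\section{The factorization algorithm}
We now take $K=\Q_p$. The input polynomial $f\in\Z[x]$ is monic of degree $n$, with coefficients in $[0,p^k)$, and $M=\min(n,k)$.

\subsection{Description of the algorithm}\label{secalg}
Besides factorization over $\F_p$, Hensel lifting and linear algebra over $\Z$, we use two known routines.
\begin{itemize}
\item[(R1)] Given a monic $g\in\Z[x]$, a prime $p$ and $k\ge1$, one can compute the irreducible factors of $g$ in $\Z_p[x]$, modulo $p^k$, in expected time polynomial in the size of $g$, $k$ and $\log p$ \cite{Chi,CG}. Repeated factors are first removed by a gcd computation over $\Q$. In practice one would use the Montes algorithm \cite{GMN}, with the lifting procedure of \cite{GNP}.
\item[(R2)] Given a monic irreducible $g\in\Z[x]$ and a prime $p$, one can compute a $p$-maximal order of $\Q[x]/(g)$ containing $\Z[x]/(g)$, and its $p$-radical, in deterministic polynomial time \cite{BL}.
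\end{itemize}

Suppose that $\phi\in\Z[x]$ is monic of degree $m$ and irreducible in $\Z_p[x]$. Then the radical given by (R2) is a prime ideal $\p$, and the condition in (\ref{defU}) reads
$$
f(\theta)+p^ku(\theta)\in\p^{\gamma e_L}\qquad(u\in\Z[x],\ \gamma\in e_L^{-1}\Z).
$$
For $k\le\gamma<2k$, this is a system of linear congruences of polynomial size, which depends only on $u$ modulo $p^k$. Hence, in deterministic polynomial time, we either find that $U_\gamma(\phi)$ is empty, or we compute $u_0,\dots,u_m\in\Z[x]$ with
\begin{equation}\label{basis}
U_\gamma(\phi)=u_0+\Z_pu_1+\dots+\Z_pu_m.
\end{equation}
By choosing the $m$ coefficients at random modulo $p^k$, we get a uniformly distributed element of $U_\gamma(\phi)$ modulo $p^k$.

\vskip 3mm
\noindent{\bf ALGORITHM SPLIT}

\noindent INPUT: A monic $f\in\Z[x]$, a prime $p$, and positive integers $k$, $T$.

\noindent OUTPUT: A nontrivial factorization of $f$ modulo $p^k$, or the word ``irreducible''.

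\st1 Factor $f$ modulo $p$. If it is irreducible, return ``irreducible''. If it is not primary, return a factorization obtained by Hensel lifting. Otherwise, write $f\equiv\phi_0^\ell\pmod p$.

\st2 If $\phi_0$ divides $f$ modulo $p^k$, or $f$ is reducible in $\Z_p[x]$, return the corresponding factorization.

\st3 FOR every divisor $r$ of $n$, with $2\le r\le M$ and $p\nmid r$, do

\stst4 Compute the monic $\phi\in\Z[x]$, with coefficients in $[0,p^k)$, that is congruent to $\App_r(f)$ modulo $p^k$.

\stst5 If $\phi$ divides $f$ modulo $p^k$, return this factorization. Otherwise, if $\phi$ is reducible in $\Z_p[x]$, go to the next $r$.

\stst6 FOR every $\gamma\in e_L^{-1}\Z$ with $k\le\gamma<2k$ and $U_\gamma(\phi)\ne\emptyset$, repeat $T$ times: draw a random $u\in U_\gamma(\phi)$ modulo $p^k$ and, if $f+p^ku$ is reducible in $\Z_p[x]$, return a nontrivial factorization of it modulo $p^k$.

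\st7 Return ``irreducible''.

\subsection{Correctness and running time}
There are at most $n^2k$ pairs $(r,\gamma)$, and the polynomials submitted to (R1) and (R2) have degree at most $n$ and coefficients of $O(k\log p)$ bits. Thus, SPLIT runs in expected time polynomial in $n$, $k$, $\log p$ and $T$. Every factorization that it returns is correct. The only possible error is to declare a reducible polynomial irreducible, and the results of sections 3 and 4 bound its probability. We arrive at our main result.

\begin{theorem}\label{main}
There is a randomized algorithm that, given a monic $f\in\Z[x]$ of degree $n$, integers $k,\tau\ge1$ and a prime $p\ge16^{\min(n,k)}$, computes monic polynomials $f_1,\dots,f_j\in\Z[x]$ of positive degree with
$$
f\equiv f_1\cdots f_j\pmod{p^k}.
$$
With probability at least $1-2^{-\tau}$, all $f_i$ are irreducible modulo $p^k$. The expected running time is polynomial in $n$, $k$, $\log p$ and $\tau$.
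\end{theorem}

\begin{proof}
We have $p>n$ or $p>k$. Suppose that $f$ is reducible modulo $p^k$ and that SPLIT does not stop at steps 1 or 2. Then Theorem \ref{structure} applies. If the algorithm has not stopped earlier, it reaches step 6 with the pair $(r,\gamma)$ given by that theorem. In case a), the first draw succeeds.

In case b), the map $c$ is affine, and it factors through reduction modulo $p^k$ because $\gamma<2k$. Hence, $c(u)$ is uniformly distributed in $A=c(U)$. We have $p\nmid d$ and $N=d\,[\F\colon\kappa]\le M$, so that $|\kappa|\ge p\ge16^N$. By Theorem \ref{gap} and Lemma \ref{residual}, each draw succeeds with probability at least $1/(2M)$. Therefore, the probability of error is at most $\exp(-T/(2M))$.

Take $T=2M(\tau+n)$, and apply SPLIT recursively to the factors found. They have smaller degree, so they satisfy the hypothesis on $p$. There are fewer than $2n$ calls, and the total probability of error is less than $2n\exp(-\tau-n)<2^{-\tau}$.
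\end{proof}

\subsection{Absolute irreducibility}\label{secabs}
We say that $f$ is \emph{absolutely irreducible modulo $p^k$} if it is irreducible modulo $p^k$ over every finite unramified extension of $\Q_p$; that is, over every Galois ring of characteristic $p^k$.

\begin{theorem}\label{absolute}
Given a monic $f\in\Z[x]$ of degree $n$, an integer $k\ge1$ and a prime $p$ such that $p\nmid n$ or $p\ge k$, one can decide whether $f$ is absolutely irreducible modulo $p^k$ in deterministic time polynomial in $n$, $k$ and $\log p$.
\end{theorem}

\begin{proof}
Call a monic $g\in\Z[x]$ \emph{totally ramified} if it is irreducible over $\Q_p$ and its roots generate totally ramified extensions. This can be tested in deterministic polynomial time: $g$ must be irreducible over $\Q$ \cite{LLL}, and the quotient of the order given by (R2) by its $p$-radical must be $\F_p$. If $\deg g\le n$ and $K$ is unramified of degree divisible by $n!$, then $g$ is totally ramified if and only if it is irreducible over $K$.

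We may assume that $n\ge2$. If the squarefree part of $f$ modulo $p$ is not linear, the answer is negative by Hensel's lemma. Otherwise, we take a linear lift $\phi_0$ of it, and we run steps 2--7 of SPLIT with two changes. We read ``reducible in $\Z_p[x]$'' as ``not totally ramified'', and in step 6 we test the $m+1$ elements $u_0,u_0+u_1,\dots,u_0+u_m$ given by (\ref{basis}), instead of random ones. Where SPLIT would return a factorization, we give a negative answer, which is clearly correct.

Conversely, suppose that $f$ is reducible modulo $p^k$ over some unramified $K$. We may assume that $n!$ divides $[K\colon\Q_p]$. Suppose that the procedure reaches step 7. Then Theorem \ref{structure} applies over $K$ and gives a pair $(r,\gamma)$. The polynomial $\phi$ of step 4 is irreducible over $K$, so it is totally ramified and $\F=\OO/p\OO$. The fields $K(\theta)$ and $\Q_p(\theta)$ have the same value group, so that $\gamma$ is one of the values examined.

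Let $w_1=1,w_2,\dots$ be a $\Z_p$-basis of $\OO$. Since $\Q_p(\theta)$ has residue field $\F_p$, we have $v(\sum w_iz_i)=\min v(z_i)$ for all $z_i\in\Q_p(\theta)$. Therefore, the set $U_\gamma(\phi)$ over $\Q_p$ is nonempty, and the corresponding set over $K$ is
$$
U=u_0+\OO u_1+\dots+\OO u_m.
$$
All the tested polynomials $F_u$ are totally ramified. This excludes case a) of Theorem \ref{structure}. In case b), Lemma \ref{residual} shows that their residual polynomials are primary, with all their roots in $\F$. Thus, each of them has the form $(y-a)^d$. They have the same coefficient of $y^{d-1}$, because $d\ge2$; since $p\nmid d$, they are all equal. Hence, the affine map $c$ takes the same value on the $m+1$ tested elements, and it is constant on $U$. Then $R(F_u)$ is primary for all $u\in U$, which contradicts the theorem.
\end{proof}

\subsection{An example}
Let $p$ be odd, and consider
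$$
f(x)=(x^2-p^5)^2+p^9x.
$$
A root $\alpha$ satisfies $v(\alpha)=5/2$ and $v(\alpha^2-p^5)=23/4$, so that $f$ is irreducible in $\Z_p[x]$. Its discriminant has valuation $\delta=33$. The approximate roots are $\App_4(f)=x$ and $\phi=\App_2(f)=x^2-p^5$.

Take $k=11$, which is below both $\delta$ and $2\delta/n$. Neither approximate root divides $f$ modulo $p^{11}$. For $r=4$ all the sets $U_\gamma$ with $\gamma\ge11$ are empty, since $f(0)=p^{10}$. For $r=2$ and $\gamma=11$, the set $U_\gamma(\phi)$ contains all polynomials of degree at most one. On the disc of centre $\sqrt{p^5}$ and $\rho=3$, we have $\la=11/2$ and $e=1$. With $b=p^3x$, we get
$$
R(f+p^{11}u)=y^2+\overline{u(0)}.
$$
Thus, about half of the draws succeed. For instance, $u=-1$ gives
$$
f(x)-p^{11}=(x^2+p^3x-p^5)(x^2-p^3x+p^6-p^5).
$$
For $k=12$, all the sets $U_\gamma$ with $\gamma\ge12$ are empty, and $f$ is irreducible modulo $p^{12}$.

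\section{Some remarks on the remaining primes}
Theorem \ref{structure} does not require $p$ to be large. When the field $\kappa$ is too small for Theorem \ref{gap}, the whole field $\F$ is small too, and more draws are enough.

\begin{proposition}
Suppose that $p\nmid n$ or $p\ge k$. With $T=4^{M^2}\tau$, the algorithm SPLIT errs with probability at most $2^{-\tau}$.
\end{proposition}

\begin{proof}
Only case b) of Theorem \ref{structure} needs attention. If $|\kappa|\ge16^M$, a draw succeeds with probability at least $1/(2M)$, as before. Otherwise, $|\F|<16^{M^2/2}=4^{M^2}$, because $[\F\colon\kappa]\le M/2$. At least one value of $c$ is successful, so that a draw succeeds with probability at least $4^{-M^2}$.
\end{proof}

The question studied in section 4 is not an artifact of the method. Let $\F=\F_p(\zeta)$ have degree $s\ge2$, and let $\psi\in\F[y]$ be any monic polynomial of degree $d\ge2$. Take a monic lift $g\in\Z[x]$ of the minimal polynomial of $\zeta$, and write $\psi=y^d+\sum_{i<d}\overline{C_i}(\zeta)y^i$, with $C_i\in\Z[x]$ of degree less than $s$. Define
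$$
\phi(x)=p^sg(x/p),\qquad f=\phi^d+\sum_{i<d}p^{(d-i)(s+1)}C_i(x/p)\,\phi^i,\qquad k=d(s+1).
$$
Let $\theta$ be the root of $\phi$ with $\overline{\theta/p}=\zeta$. It is a centre of the disc around it with $\rho=2$, and $\la=s+1$, $e=1$. Take $b=p^{s+1}$. Since $\mu(x)=1$, every lift $f+p^ku$ has residual polynomial $\psi+\overline{u(0)}$. By Lemma \ref{residual}, $f$ is irreducible modulo $p^k$ if $\psi+t$ is irreducible for all $t\in\F_p$, and it is reducible if some $\psi+t$ is not primary.

Thus, a polynomial-time algorithm for all $p>n$ would distinguish between these two situations. For $p$ polynomial in $ds$ this can be done by trying all $t$, and for $p\ge16^{ds}$ it is done by Theorem \ref{gap}. We do not know how to do it in the range in between. For the primes $p<k$ that divide $n$ the difficulty comes earlier: the integer $r$ may be divisible by $p$, and then Lemma \ref{app} no longer provides a key polynomial that can be computed from $f$ alone.

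\end{document}
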